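\documentclass{article}
\usepackage{times}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3.5cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Pe}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Time Discrete Curvature Flow in the Space of Partitions:\\ Flat Flows are Brakke Flows}
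\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies the variational time discretization of mean curvature flow due to Almgren, Taylor and Wang and to Luckhaus and Sturzenhecker. Its limits, the flat flows, are known to be distributional solutions if no surface area is lost in the limit. Here, no such hypothesis is made. In every dimension, the discrete interfaces are shown to converge along subsequences to an integral Brakke flow, whose mean curvature vector transports the enclosed set. The result extends to any number of phases with arbitrary surface tensions satisfying the strict triangle inequality, in which case the Brakke flow is rectifiable. The proof resembles the analysis of time discrete image metamorphosis by Berkels, Effland and Rumpf. Consecutive interfaces are linked by matching deformations, and the change of energy is evaluated along the resulting transport paths. Such deformations are constructed on all but a vanishing part of the interfaces, and the remaining part is controlled by minimality.
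\end{abstract}

\section{Introduction}\label{sec:intro}
Mean curvature flow is the gradient flow of surface area and the basic model for the motion of phase and grain boundaries. Since smooth solutions develop singularities, several notions of weak solution have been introduced. The oldest is that of Brakke \cite{Br78}, which rests on a localized energy inequality and carries a partial regularity theory. Brakke flows arise as limits of the Allen--Cahn equation \cite{Il93,To03} and of elliptic regularization \cite{Il94,SW20}. For several phases with equal surface tensions they were constructed by Kim and Tonegawa \cite{KT17}. Stuvard and Tonegawa \cite{ST24} showed that a variant of this construction also transports the phases with the correct velocity; see \cite{Ta24} for two phases and elliptic regularization.

The most direct use of the gradient flow structure is the variational time discretization of Almgren, Taylor and Wang \cite{ATW93} and Luckhaus and Sturzenhecker \cite{LS95}. Its limits are called flat flows. They agree with the smooth flow as long as the latter exists \cite{ATW93}, and with the level set flow in the absence of fattening \cite{Ch04}. In \cite{LS95} they are shown to be distributional solutions \emph{provided} that the time integrals of the perimeters converge. De Philippis and Laux \cite{DL20} verified this hypothesis for strictly outward minimizing initial sets. For partitions, limits of a similar scheme are constructed in \cite{BK18}. The convergence theorems for multiphase thresholding \cite{LO16} and for the vectorial Allen--Cahn equation \cite{LSi18} assume convergence of the energies as well, and so does the proof of Brakke's inequality for thresholding in \cite{LO20}. The difficulty of localizing the energy inequality is avoided by the solution concept of Hensel and Laux \cite{HL21}, which asks only for a global inequality.

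To our knowledge, it has remained open since \cite{ATW93,LS95} whether the scheme produces Brakke flows, and which law of motion a general flat flow obeys. In this paper, we settle both questions without any assumption on the energies (Theorem \ref{thm:main} and Corollary \ref{cor:two}). The result holds in all dimensions and for any number of phases. In particular, it yields Brakke flows with the transport property of \cite{ST24} for unequal surface tensions.

The method has an analogue in imaging. Berkels, Effland and Rumpf \cite{BER15} pass to the limit in a discrete path of images by attaching a matching deformation to each pair of consecutive images. They use its difference quotient as a motion field and expand the energy around the identity. The material derivative is then identified along the discrete transport paths, since the Eulerian formulation lacks compactness. We treat consecutive interfaces in a similar way, reading Brakke's inequality as a bound on the material derivative of the surface measure. In contrast to \cite{BER15}, the scheme does not supply the deformations, and they do not exist where the topology changes. The two main steps are to construct them on most of the interface and to show that the rest cannot spoil the inequality.

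We begin with a short review of the two notions of flow and of the two classical theorems on which the analysis relies.

\paragraph{Flat flows}
Given a time step $\tau>0$ and a bounded set $E^0\subset\R^d$ of finite perimeter, one chooses $E^k$ as a minimizer of
\begin{equation}\label{eq:ATW}
E\mapsto \Per(E)+\frac1\tau\int_{E\triangle E^{k-1}}\dist(x,\partial E^{k-1})\d x\,.
\end{equation}
Here, $\partial E^{k-1}$ is the support of the perimeter measure. A \emph{flat flow} is an $L^1$-limit, for all times, of the piecewise constant interpolations along a sequence $\tau\to0$. On the length scale $\sqrt\tau$ the sets $E^k$ almost minimize the perimeter. This has been used to compare the scheme with smooth flows \cite{ATW93,JN24}, and it gives access to the following form of De Giorgi's regularity theorem, see \cite{Tam82} and \cite[Chapters 21, 22 and 26]{Ma12}.
\begin{itemize}
\item[(R)] Let the sets $A_n$ satisfy $\Per(A_n;B_r)\le\Per(A';B_r)+\Lambda|A_n\triangle A'|$ whenever $A_n\triangle A'\Subset B_r$, and let them converge in $L^1(B_r)$ to $\{y_d<0\}$. Then there is $r'=r'(d,r,\Lambda)>0$ such that, for large $n$, the set $A_n$ agrees in $\{|y'|<r',\,|y_d|<r'\}$ with the subgraph of a function $f_n$. The $f_n$ are bounded in $C^{1,1/4}$ and tend to $0$ in $C^1$.
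\end{itemize}

\paragraph{Brakke flows}
A Radon measure $\mu$ on $\R^d$ is \emph{rectifiable} if $\mu=\theta\Ha^{d-1}\res M$ for a countably $(d-1)$-rectifiable set $M$ and a density $\theta>0$. It is \emph{integral} if $\theta$ takes integer values. We write $T_x\mu$ for the orthogonal projection onto the approximate tangent plane. The measure has \emph{mean curvature} $H$ if
\[
\delta\mu(X):=\int T_x\mu:DX\d\mu=-\int H\cdot X\d\mu\qquad\text{for all }X\in C^1_c(\R^d,\R^d)\,.
\]
A family $(\mu_t)_{t\ge0}$ is a \emph{Brakke flow} if two conditions hold. First, for a.e.\ $t$ the measure $\mu_t$ is rectifiable and has a mean curvature $H(t,\cdot)$ normal to its tangent planes, with $H\in L^2(\mathrm d\mu_t\d t)$. Second,
\begin{equation}\label{eq:brakke}
\int\varphi(t,\cdot)\d\mu_t-\int\varphi(s,\cdot)\d\mu_s\le\int_s^t\!\!\int\partial_t\varphi+H\cdot\nabla\varphi-\varphi|H|^2\d\mu_r\d r
\end{equation}
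for all $0\le s<t$ and all nonnegative $\varphi\in C_c^\infty([0,\infty)\times\R^d)$. In particular, $\partial_t\mu+\Div(H\mu)\le-|H|^2\mu$. We will use Allard's compactness theorem \cite{Al72}, \cite[\S42]{Si83}.
\begin{itemize}
\item[(A)] Let $\mu_n\rightharpoonup\mu$, where the $\mu_n$ are rectifiable, are supported in a fixed compact set, have densities at least $\theta_0>0$, and have mean curvatures $H_n$ with $\sup_n\int|H_n|^2\d\mu_n<\infty$. Then $\mu$ is rectifiable with density at least $\theta_0$, and it is integral if all $\mu_n$ are. Moreover, $\int f(x,T_x\mu_n)\d\mu_n\to\int f(x,T_x\mu)\d\mu$ for every continuous $f$.
\end{itemize}

\section{The variational time discretization}\label{sec:model}
Let $d\ge2$ and $N\ge2$. We make the following assumptions on the surface tensions $\sigma_{ij}=\sigma(i,j)$, $1\le i,j\le N$:
\begin{itemize}
\item[(S1)] $\sigma_{ii}=0$ and $\sigma_{ij}=\sigma_{ji}>0$ for $i\ne j$, and
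\item[(S2)] there is $\kappa>0$ with $\sigma_{ik}+\sigma_{kj}-\sigma_{ij}\ge2\kappa$ whenever $k\notin\{i,j\}$.
\end{itemize}
Given (S1), condition (S2) is the strict triangle inequality. The smallest and largest $\sigma_{ij}$ with $i\neq j$ are denoted by $\sigma_{\min}$ and $\sigma_{\max}$, and $\kappa\le\sigma_{\min}$. Constants $c,C>0$ depend only on $d$ and $\sigma$, unless a subscript indicates otherwise. We write $B_r(A)$ for the open $r$-neighborhood of a set $A$.

A \emph{partition} is a measurable map $E:\R^d\to\{1,\dots,N\}$ whose phases $E_i=\{E=i\}$ have finite volume and finite perimeter for $i<N$. Let $\nu_i$ be the outer normal on the reduced boundary $\partial^*E_i$ and $\Gamma_{ij}=\partial^*E_i\cap\partial^*E_j$. The surface measure, the energy and the interface of $E$ are
\[
\mu_E=\sum_{i<j}\sigma_{ij}\Ha^{d-1}\res\Gamma_{ij}\,,\qquad \Pe[E]=\mu_E(\R^d)\,,\qquad \Sigma(E)=\operatorname{supp}\mu_E\,.
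\]
We use the representative of $E$ that is locally constant outside $\Sigma(E)$, and set $d_E=\dist(\cdot,\Sigma(E))$.

We recall two standard facts (cf.\ \cite{AFP00,Wh96}). First, for a real function $f$ of the labels,
\[
|D(f\circ E)|=\sum_{i<j}|f(i)-f(j)|\,\Ha^{d-1}\res\Gamma_{ij}\,.
\]
Hence $\mu_E$ is the least upper bound of the measures $|D\sigma(i,E)|$, $1\le i\le N$, and $E\mapsto\mu_E(U)$ is $L^1$-lower semicontinuous for open $U$. Second, let $U_s$ be concentric balls of radius $s$, or the sets $\{\varphi>s\}$ for some $\varphi\in C_c^\infty(\R^d)$. For a.e.\ $s>0$, the partition $E^{(s)}$ that equals $G$ in $U_s$ and $E$ elsewhere satisfies
\begin{equation}\label{eq:glue}
\mu_{E^{(s)}}\le\mu_G\res U_s+\mu_E\res(\R^d\setminus U_s)+\sigma_{\max}\Ha^{d-1}\res(\partial U_s\cap\{E\ne G\})\,.
\end{equation}
We call $E$ \emph{$\Lambda$-minimal} in an open ball $B$ if $\mu_E(B)\le\mu_G(B)+\Lambda|\{E\ne G\}|$ whenever $\{E\ne G\}\Subset B$. By \eqref{eq:glue} and lower semicontinuity, this property passes to $L^1$-limits.

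The cost of a step from $F$ to $E$ is measured by the \emph{matching functional}
\[
\W[F,E]=\int_{\R^d}\sigma(F(x),E(x))\,d_F(x)\d x\,.
\]

\begin{definition}\label{def:flow}
Let $E^0$ be a partition with $|\Sigma(E^0)|=0$ that equals $N$ outside a closed cube $Q$. A \emph{discrete flow} with time step $\tau>0$ is a sequence $(E^k)_{k\ge0}$ in which $E^k$ minimizes
\begin{equation}\label{eq:scheme}
E\mapsto\Pe[E]+\frac1\tau\W[F,E]
\end{equation}
for $F=E^{k-1}$. If $\Sigma(E^{k-1})=\emptyset$, we set $E^k=E^{k-1}$.
\end{definition}

For $N=2$ and $\sigma_{12}=1$ this is exactly \eqref{eq:ATW}. For $N\ge3$ it differs from the scheme in \cite{BK18}, which also penalizes the distance to the phase being entered. The weight $\sigma$ in $\W$ makes every interface move by its mean curvature, as Brakke's definition requires. The condition $|\Sigma(E^0)|=0$ serves only to attain the initial datum. We abbreviate $\mu^k=\mu_{E^k}$, $\W_k=\W[E^{k-1},E^k]$ and $\Pe_0=\Pe[E^0]$. Using $E^{k-1}$ as a competitor, we obtain for all $K\geq1$
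\begin{equation}\label{eq:energy}
\Pe[E^K]+\frac1\tau\sum_{k=1}^K\W_k\le\Pe_0\,.
\end{equation}

\section{Well-posedness of the scheme and a priori estimates}\label{sec:apriori}
In this section, we show that discrete flows exist and collect their basic properties. For two phases the estimates of Proposition \ref{prop:step} go back to \cite{ATW93,LS95}. We start with a version of the elimination theorem of Leonardi \cite{Le01}, see also \cite{Wh96}.

\begin{lemma}[Elimination of small phases]\label{lem:elim}
For every $\Lambda>0$ there is $\vartheta>0$ with the following property. Let $E$ be $\Lambda/r$-minimal in $B_r(x)$, let $i,j$ be labels, not necessarily distinct, and let $I=\R^d\setminus(E_i\cup E_j)$. If $|I\cap B_r(x)|\le\vartheta r^d$, then $|I\cap B_{r/2}(x)|=0$.
\end{lemma}
\begin{proof}
We may take $x=0$ and $r=1$. We claim that for each $s<1$ the points of $I\cap B_1$ can be relabelled so that the result $G$ satisfies
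\begin{equation}\label{eq:relabel}
\mu_G(B_s)\le\mu_E(B_s)-\kappa\Per(I;B_s)\,.
\end{equation}
For $i=j$ take $G\equiv i$. For $i\ne j$ let $f(k)=\frac12(\sigma_{ik}-\sigma_{jk}+\sigma_{ij})\in[0,\sigma_{ij}]$, so that $f(i)=0$ and $f(j)=\sigma_{ij}$. If $k\ne l$ and $\{k,l\}\ne\{i,j\}$, then one of $i,j$ lies outside $\{k,l\}$, and (S2) gives $|f(k)-f(l)|\le\sigma_{kl}-\kappa$. For $a\in(0,\sigma_{ij})$ let $G_a$ equal $j$ on $\{f\circ E>a\}$ and $i$ elsewhere. By the coarea formula, the mean of $\mu_{G_a}(B_s)$ over $a$ is $|D(f\circ E)|(B_s)$. This is at most the right-hand side of \eqref{eq:relabel}, which proves the claim.

Let $m(s)=|I\cap B_s|$. From \eqref{eq:glue}, \eqref{eq:relabel} and minimality we get $\kappa\Per(I;B_s)\le\sigma_{\max}m'(s)+\Lambda m(s)$ for a.e.\ $s$. The isoperimetric inequality for $I\cap B_s$ yields $c\,m^{1-1/d}\le m'+C\Lambda m$. For small $\vartheta$ the last term is absorbed, so that $(m^{1/d})'\ge c/(2d)$ wherever $m>0$. If $m(1/2)>0$, this contradicts $m(1)\le\vartheta$ for small $\vartheta$.
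\end{proof}

\begin{proposition}[Well-posedness of one step]\label{prop:step}
Let $F$ be a partition with $\Sigma(F)\neq\emptyset$ that equals $N$ outside $Q$. Then \eqref{eq:scheme} has a minimizer. Every minimizer $E$ equals $N$ outside $Q$ and has the following properties, where $R\ge1$.
\begin{itemize}
\item[(i)] $E$ is $CR/\sqrt\tau$-minimal in every ball of radius $R\sqrt\tau$.
\item[(ii)] For $r\le R\sqrt\tau$ and all $x$ one has $\mu_E(B_r(x))\le C_Rr^{d-1}$. If $x\in\Sigma(E)$, then also $\mu_E(B_r(x))\ge c_Rr^{d-1}$ and $|B_r(x)\setminus E_i|\ge c_Rr^d$ for every $i$.
\item[(iii)] With the Lipschitz functions $p_j=\sigma(F,j)\,d_F$, the measure $\mu_E$ has the mean curvature
\begin{equation}\label{eq:EL}
H=\frac{p_i-p_j}{\tau\sigma_{ij}}\,\nu_i\quad\text{on }\Gamma_{ij}\,,\qquad\text{and}\qquad\int|H|^2\d\mu_E\le\frac C{\tau^2}\W[F,E]\,.
\end{equation}
\end{itemize}
\end{proposition}
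\begin{proof}
The proof has four steps.

{\em Step 1}. Let $\Pi$ be one of the $2d$ open half-spaces that are disjoint from $Q$ and bounded by the plane of a face. For any partition $E$, the trace from $\Pi$ of the $BV$ function $\sigma(N,E)$ has integral over $\partial\Pi$ at most $|D\sigma(N,E)|(\Pi)\le\mu_E(\Pi)$. By the triangle inequality, setting $E=N$ on $\Pi$ therefore does not increase $\Pe$. It strictly decreases $\W[F,\cdot]$ unless nothing is changed. Hence we may minimize among partitions equal to $N$ outside $Q$, where the direct method applies, and all minimizers lie in this class.

{\em Step 2}. We show that
\begin{equation}\label{eq:Linfty}
d_F\le C\sqrt\tau\qquad\text{on }\Sigma(E)\,.
\end{equation}
Let $x\in\Sigma(E)$ with $\rho=d_F(x)/2>0$. Then $F$ equals a constant $i$ on $B_{2\rho}(x)$, and $m(s)=|B_s(x)\setminus E_i|$ is positive for all $s>0$. We compare $E$ with the partition obtained by setting $E=i$ in $B_s(x)$. This gives, for a.e.\ $s<\rho$,
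\[
\sigma_{\min}\Per(E_i;B_s(x))+\sigma_{\min}\frac\rho\tau\,m(s)\le\sigma_{\max}m'(s)\,.
\]
The first term and the isoperimetric inequality imply $m(s)\ge cs^d$. Since $m'(s)\le Cs^{d-1}$, the second term then implies $\rho s\le C\tau$. Letting $s\to\rho$ proves \eqref{eq:Linfty}.

{\em Step 3}. In a ball of radius $R\sqrt\tau$ that misses $\Sigma(E)$, assertion (i) is trivial. Otherwise $d_F\le CR\sqrt\tau$ on the ball by \eqref{eq:Linfty}, and (i) follows from the minimality of $E$. The upper bound in (ii) is obtained by comparison with a partition that is constant in $B_r(x)$. The volume bound is Lemma \ref{lem:elim} with $i=j$. The lower bound for $\mu_E$ follows from the relative isoperimetric inequality for the largest phase in $B_r(x)$.

{\em Step 4}. The $p_j$ are Lipschitz because $F$ is locally constant where $d_F>0$. We have $\W[F,E]=\sum_j\int_{E_j}p_j\d x$. Along the flow of $X\in C_c^\infty(\R^d,\R^d)$, the derivative of this expression is $\sum_{i<j}\int_{\Gamma_{ij}}(p_i-p_j)X\cdot\nu_i\d\Ha^{d-1}$. This gives the formula for $H$, and $|H|\le d_F/\tau$ by the triangle inequality.

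Let $x\in\Sigma(E)$ with $s=d_F(x)>0$. On $B_{s/2}(x)$ the partition $F$ is constant and $d_F\ge s/2$. Hence \eqref{eq:Linfty} and (ii) give
\[
\int_{B_{5s/2}(x)}d_F^2\d\mu_E\le Cs^{d+1}\le C\int_{B_{s/2}(x)}\sigma(F,E)\,d_F\d y\,.
\]
Vitali's covering lemma yields $\int d_F^2\d\mu_E\le C\W[F,E]$, which proves (iii).
\end{proof}

From now on, a \emph{step} is a pair $(F,E)=(E^{k-1},E^k)$ with $k\ge2$ and $\Sigma(F)\ne\emptyset$. Thus Proposition \ref{prop:step} applies to both $F$ and $E$. Indices $k$ with $\Sigma(E^{k-1})=\emptyset$ contribute nothing to the sums below.

\begin{lemma}[Localized comparison]\label{lem:local}
Let $(F,E)$ be a step.
\begin{itemize}
\item[(i)] If $G$ is a partition with $G(x)\in\{E(x),F(x)\}$ for a.e.\ $x$, then for all nonnegative $\varphi\in C_c^\infty(\R^d)$
\begin{equation}\label{eq:cut}
\int\varphi\d\mu_E\le\int\varphi\d\mu_G+\sigma_{\max}\|\nabla\varphi\|_\infty\,|\{E\ne G\}|\,.
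\end{equation}
\item[(ii)] For every Borel set $A$ and $0<r\le\sqrt\tau$,
\begin{equation}\label{eq:vol}
|A\cap\{E\ne F\}|\le Cr\,\mu_F(B_{2r}(A))+\frac Cr\W[F,E]\,.
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $E^{(s)}$ be as in \eqref{eq:glue} with $U_s=\{\varphi>s\}$. It equals $F$ wherever it differs from $E$, so that $\W[F,E^{(s)}]\le\W[F,E]$. Thus $\Pe[E]\le\Pe[E^{(s)}]$, and for a.e.\ $s>0$
\[
\mu_E(U_s)\le\mu_G(U_s)+\sigma_{\max}\Ha^{d-1}(\partial U_s\cap\{E\ne G\})\,.
\]
It remains to integrate over $s$ and to use the coarea formula.

(ii) The set $\{E\ne F,\ d_F\ge r\}$ has volume at most $C\W[F,E]/r$. Choose a maximal $r$-separated family $(x_a)$ in $\Sigma(F)\cap B_r(A)$. The balls $B_{2r}(x_a)$ cover $A\cap\{d_F<r\}$. The balls $B_{r/2}(x_a)$ are disjoint, lie in $B_{2r}(A)$, and satisfy $r^d\le Cr\mu_F(B_{r/2}(x_a))$.
\end{proof}

With $G=F$, estimate \eqref{eq:cut} is a localized energy inequality. However, it lacks the dissipation term of \eqref{eq:brakke}, and its error is as large as the transport term. We will therefore use it only on a small part of the interface.

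\section{Matching of consecutive interfaces}\label{sec:matching}
We now single out the points near which two consecutive interfaces can be matched by a small deformation.

\begin{definition}\label{def:flat}
Let $(F,E)$ be a step, $\eps\in(0,1)$ and $\rho=\eps\sqrt\tau$. A point $x\in\Sigma(E)\cup\Sigma(F)$ is \emph{$\eps$-flat} if there are orthonormal coordinates $(y',y_d)$ centered at $x$, labels $i\ne j$, and functions $f\in C^2$, $g\in C^1$ on $\{|y'|<\rho\}$ with
\[
|f|,|g|\le\eps\rho\,,\qquad|\nabla f|,|\nabla g|\le\eps\,,\qquad|\nabla^2f|\le\eps/\sqrt\tau\,,
\]
such that the following holds in the cylinder $\{|y'|<\rho,\ |y_d|<\rho\}$. The partition $E$ equals $i$ below and $j$ above the graph of $f$, and $F$ equals $i$ below and $j$ above the graph of $g$. The set of points of $\Sigma(E)\cup\Sigma(F)$ that are not $\eps$-flat is denoted by $Z$, or by $Z_k$ for the $k$-th step.
\end{definition}

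The cylinder shrinks with $\tau$. Hence, flatness does not prevent several sheets from merging in the limit, and this is the reason why no assumption on the energies is needed.

\begin{proposition}[A criterion for flatness]\label{prop:crit}
There is $\eps_0=\eps_0(d,\sigma)>0$ such that for all $\eps\in(0,\eps_0)$ and $R\ge1$ there is $\delta>0$ with the following property. Let $(F,E)$ be a step, $Y\in\{E,F\}$, $x\in\R^d$ and $B=B_{(R+1)\sqrt\tau}(x)$. If $T$ is the orthogonal projection onto a hyperplane and
\begin{equation}\label{eq:excess}
\tau^{-\frac{d-1}2}\int_B|T_y\mu_Y-T|\d\mu_Y(y)+\tau^{-\frac d2}\,|B\cap\{E\ne F\}|\le\delta\,,
\end{equation}
then $x\notin B_{R\sqrt\tau}(Z)$.
\end{proposition}
\begin{proof}
By scaling and translation we may take $\tau=1$ and $x=0$. Suppose that there are steps $(F^{(n)},E^{(n)})$ for which the left-hand side of \eqref{eq:excess} tends to $0$, and points $z_n\in B_R$ of their interfaces that are not $\eps$-flat. We pass to a subsequence with $z_n\to z$ and $T_n\to T$, and choose coordinates such that $T$ projects onto $\{y_d=0\}$.

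{\em Step 1}. By Proposition \ref{prop:step}(ii) and \eqref{eq:excess}, a further subsequence of $E^{(n)}$ and $F^{(n)}$ converges in $L^1(B_{R+1})$ to a common limit $E^\infty$. For a unit vector $e$ in the range of $T_n$, the normal $\nu$ of an interface satisfies $|\nu\cdot e|\le|T_y\mu_Y-T_n|$. Thus $E^\infty$ depends only on $y_d$, and it has locally finitely many jumps. One jump is at height $z_d$, because the volume bound in Proposition \ref{prop:step}(ii) passes to the limit. Moreover, $E^\infty$ is $C$-minimal in $B_1(z)$ by Proposition \ref{prop:step}(i) with $R=1$.

{\em Step 2}. Suppose that an adjacent jump is at distance $h<1/4$. Within $\{|y'-z'|<1/2\}$ we give the layer between the two jumps the label of a neighboring layer. By (S2), this saves horizontal interface energy of at least $2\kappa$ per unit area. The new lateral interface and the volume term cost at most $Ch$. Therefore $h\ge c_0$ for some $c_0=c_0(d,\sigma)\in(0,1/4)$. Hence, in $B_{c_0}(z)$ the limit consists of two phases $i$ and $j$ separated by a plane.

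{\em Step 3}. By Lemma \ref{lem:elim}, for large $n$ both $E^{(n)}$ and $F^{(n)}$ take only the values $i$ and $j$ in $B_{c_0/2}(z)$. We apply (R) to their $i$-th phases. In a cylinder around $z$ of size $c_1=c_1(d,\sigma)$, the interfaces are graphs of functions $f_n$ and $g_n$ that are bounded in $C^{1,1/4}$ and converge in $C^1$ to the constant $z_d$. By \eqref{eq:EL}, $f_n$ is a weak solution of the prescribed mean curvature equation with uniformly Lipschitz right-hand side. Interior Schauder theory \cite{GT01} bounds $f_n$ in $C^{2,1/4}$ on the disc of radius $c_1/2$, so that $\nabla^2f_n\to0$ uniformly there. If $\eps<\eps_0:=c_1/4$, then $z_n$ is $\eps$-flat for large $n$, which is a contradiction.
\end{proof}

\begin{proposition}[Most points are flat]\label{prop:most}
For all $\eps\in(0,\eps_0)$, $R\ge1$ and $t_*>0$, and for any choice of discrete flows starting from $E^0$,
\[
\lim_{\tau\to0}\ \tau\sum_{2\le k\le t_*/\tau}(\mu^k+\mu^{k-1})\big(B_{R\sqrt\tau}(Z_k)\big)=0\,.
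\]
\end{proposition}
\begin{proof}
Fix $M>0$. By \eqref{eq:energy}, the indices with $\W_k+\W_{k-1}>M\tau^2$ contribute at most $4\Pe_0^2/M$ to the expression. It thus suffices to show that $(\mu^k+\mu^{k-1})(B_{R\sqrt\tau}(Z_k))$ tends to $0$ uniformly over the remaining indices.

Take any sequence of such steps $(F,E)$ with $\tau=\tau_n\to0$, and let $\mu_n$ be either $\mu_E$ or $\mu_F$. By \eqref{eq:EL}, the squared $L^2$-norms of the mean curvatures are at most $CM$. Along a subsequence $\mu_n\rightharpoonup\mu$, and (A) applies. Given $\gamma>0$, choose a uniformly continuous matrix field $L$ with $\int|T_x\mu-L(x)|\d\mu<\gamma$. By (A), also $\int|T_x\mu_n-L(x)|\d\mu_n<\gamma$ for large $n$.

Let $\Theta_n(x)$ be the left-hand side of \eqref{eq:excess} with $T=T_x\mu_n$, and let $\omega$ be a modulus of continuity of $L$. Fubini's theorem and the upper bound in Proposition \ref{prop:step}(ii) give
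\[
\int\Theta_n\d\mu_n\le C_R\Big(\gamma+\Pe_0\,\omega\big((R+1)\sqrt\tau\big)+\tau^{-\frac12}|\{E\ne F\}|\Big)\,.
\]
By \eqref{eq:vol} with $r=\tau$ we have $|\{E\ne F\}|\le C(\Pe_0+M)\tau$. Since $\gamma$ is arbitrary, $\int\Theta_n\d\mu_n\to0$. Proposition \ref{prop:crit} now yields $\mu_n(B_{R\sqrt\tau}(Z))\le\mu_n(\{\Theta_n>\delta\})\to0$.
\end{proof}

We are ready to prove a discrete version of Brakke's inequality. In the proof, $\eps_0$ is decreased a finite number of times, depending only on $d$.

\begin{proposition}[Discrete Brakke inequality]\label{prop:brakke}
Let $(F,E)$ be a step, $\eps\in(0,\eps_0)$, $\sqrt\tau\le\eps^3$ and $U=B_{4\sqrt\tau/\eps}(Z)$. There is a Lipschitz function $\psi:\R^d\to[0,1]$, equal to $1$ outside $U$, such that for all nonnegative $\varphi\in C_c^\infty(\R^d)$
\begin{align}
\int\varphi\d\mu_E-\int\varphi\d\mu_F&\le\tau\int\psi\,\big(H\cdot\nabla\varphi-\varphi|H|^2\big)\d\mu_E\notag\\
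&\quad+C\|\varphi\|_{C^2}\Big(\eps\tau\Pe[E]+\frac\eps\tau\W[F,E]+\frac\tau\eps\mu_F(U)\Big)\,.\label{eq:onestep}
\end{align}
\end{proposition}
\begin{proof}
With the convention $\dist(\cdot,\emptyset)=\infty$, we define
\[
\eta=\min\Big\{1,\Big(\frac{\eps}{\sqrt\tau}\dist(\cdot,Z)-1\Big)_+\Big\}\,,\qquad\psi=\eta^2\,,\qquad S=\Big\{x\in\Sigma(E):\dist(x,Z)>\frac{\sqrt\tau}{2\eps}\Big\}\,.
\]
Then $|\nabla\eta|\le\eps/\sqrt\tau$, and the restriction of $\psi$ to $\Sigma(E)$ has compact support in $S$. As before, $\rho=\eps\sqrt\tau$.

{\em Step 1. The matching deformation}. All points of $S$ are flat, so $S$ is a $C^2$ hypersurface. Where it separates the phases $i<j$, we orient it by $\nu=\nu_i$. Its shape operator $A=D\nu$ satisfies
\[
|A|\le C\eps/\sqrt\tau=C\eps^2/\rho\,,\qquad \tr A=-H\cdot\nu\,.
\]
For $x\in S$, the two closed balls of radius $\rho/4$ tangent to $S$ at $x$ lie in the cylinder around $x$ and meet the graph of $f$ only at $x$. Hence $x$ is the unique point of $\Sigma(E)$ nearest to $x+s\nu(x)$ for $|s|<\rho/4$. It follows that $(x,s)\mapsto x+s\nu(x)$ is a $C^1$ diffeomorphism of $S\times(-\rho/4,\rho/4)$ onto an open set $\mathcal T$.

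Each normal segment crosses the graph of $g$ exactly once, at a height $w(x)$, and it does so at an angle $O(\eps)$ to the normal of that graph. By the implicit function theorem $w\in C^1(S)$, and
\begin{equation}\label{eq:w}
|w|\le C\eps\rho\,,\qquad|\nabla w|\le C\eps\,,\qquad(1-C\eps)|w|\le d_F\le|w|\quad\text{on }S\,.
\end{equation}
Along the segment, $E$ jumps from $i$ to $j$ at height $0$, and $F$ does so at height $w$. We define the matching deformation $\phi(x)=x+w(x)\nu(x)$ and the motion field $v(x)=(x-\phi(x))/\tau$. If $w(x)>0$, then $F(x)=i$, and \eqref{eq:EL} gives $H=-d_F\nu/\tau$. If $w(x)<0$, then $H=d_F\nu/\tau$. In all cases,
\begin{equation}\label{eq:vH}
|v-H|\le C\eps|H|\qquad\text{on }S\,.
\end{equation}

{\em Step 2. An intermediate partition}. Let $\theta=1-\psi$. We define $G=F$ outside $\mathcal T$. On the normal segment through $x\in S$ we let $G$ jump from $i$ to $j$ at height $\theta(x)w(x)$. Thus $G$ arises from $F$ by moving each interface point the fraction $\psi$ of the way along its transport path. It differs from $F$ only in a compact subset of $\mathcal T$. Since $\theta w$ lies between $0$ and $w$, we have $G\in\{E,F\}$ a.e.

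{\em Step 3. From $F$ to $G$}. Fix $x\in S$. For a height $s$ and a tangent vector $p$, set
\[
a(s)=\varphi(x+s\nu)\det(\Id+sA)\,,\qquad J(s,p)=\det(\Id+sA)\Big(\sqrt{1+|(\Id+sA)^{-1}p|^2}-1\Big)\,.
\]
The $\varphi$-weighted area element of the normal graph of a function $u$ is $a(u)+\varphi(x+u\nu)J(u,\nabla u)$. Therefore
\[
\int\varphi\d\mu_G-\int\varphi\d\mu_F=\int_SI_1+I_2+I_3\d\mu_E\,,
\]
where, with $p=\nabla w$,
\begin{align*}
I_1&=a(\theta w)-a(w)\,,\\
I_2&=\big(\varphi(x+\theta w\nu)-\varphi(x+w\nu)\big)J(w,p)\,,\\
I_3&=\varphi(x+\theta w\nu)\big(J(\theta w,\nabla(\theta w))-J(w,p)\big)\,.
\end{align*}
We have $a'(0)=\nu\cdot(\nabla\varphi-\varphi H)$ and $|a''|\le C\|\varphi\|_{C^2}(1+\eps^2/\tau)$. Since $w\nu=-\tau v$ and $\tau\le\eps^2$, Taylor expansion gives
\[
I_1\le\tau\psi\,v\cdot(\nabla\varphi-\varphi H)+C\|\varphi\|_{C^2}\,\eps^2\tau|v|^2\,.
\]
In the relevant range $|sA|+|q|\le C\eps$, the function $J$ satisfies
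\[
0\le J(s,q)\le|q|^2\,,\qquad|\partial_qJ(s,q)-q|\le C\eps|q|\,,\qquad|\partial_sJ(s,q)|\le C|A||q|^2\,.
\]
The first bound and \eqref{eq:w} imply $I_2\le C\|\varphi\|_{C^1}\eps^2\tau|v|$. The other two imply $\frac{\mathrm d}{\mathrm d\lambda}J(\lambda w,\lambda p)\ge\frac\lambda2|p|^2$ for $\lambda\in[0,1]$, and hence
\[
J(\theta w,\theta p)-J(w,p)\le-\tfrac14(1-\theta^2)|p|^2\le-\tfrac14\psi|p|^2\,.
\]
Moreover, $\nabla(\theta w)=\theta p-\xi$ with $\xi=2\eta w\nabla\eta$, where gradients are tangential and $|\xi|\le C\eps$. By Young's inequality,
\[
J(\theta w,\theta p-\xi)-J(\theta w,\theta p)\le2(|p|+|\xi|)|\xi|\le\tfrac14\psi|p|^2+Cw^2|\nabla\eta|^2\,.
\]
The terms containing $|p|^2$ cancel when we add the last two estimates. Since $\varphi\ge0$, we obtain $I_3\le C\|\varphi\|_\infty\eps^2\tau|v|^2$. Finally, we replace $v$ by $H$ using \eqref{eq:vH} and apply \eqref{eq:EL}. This gives
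\begin{equation}\label{eq:FG}
\int\varphi\d\mu_G-\int\varphi\d\mu_F\le\tau\int\psi\big(H\cdot\nabla\varphi-\varphi|H|^2\big)\d\mu_E+C\|\varphi\|_{C^2}\,\eps\Big(\tau\Pe[E]+\frac1\tau\W[F,E]\Big)\,.
\end{equation}

{\em Step 4. From $G$ to $E$}. Let $r=\tau/\eps$, so that $r\le\eps\rho$. Consider a point $y\notin B_{3\sqrt\tau/\eps}(Z)$ with $d_F(y)<r$. A nearest point of $\Sigma(F)$ is flat, so $y$ is within $C\eps\rho$ of $\Sigma(E)$. If $x\in\Sigma(E)$ is nearest to $y$, then $\dist(x,Z)>2\sqrt\tau/\eps$. Hence $x\in S$, $\psi(x)=1$, and $y$ lies on the normal segment through $x$. Consequently $G=E$ at a.e.\ such $y$. Up to a null set we thus have
\[
\{E\ne G\}\subset\{E\ne F\}\cap\big(B_{3\sqrt\tau/\eps}(Z)\cup\{d_F\ge r\}\big)\,,
\]
and \eqref{eq:vol} yields
\[
|\{E\ne G\}|\le C\frac\tau\eps\mu_F(U)+C\frac\eps\tau\W[F,E]\,.
\]
Inserting this into \eqref{eq:cut} and adding \eqref{eq:FG} proves \eqref{eq:onestep}.
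\end{proof}

\section{Convergence of discrete flows}\label{sec:conv}
Let $t_k=k\tau$ and $k(t)=\max\{1,\lceil t/\tau\rceil\}$. We interpolate a discrete flow by $E^\tau(t)=E^{k(t)}$ and $\mu^\tau_t=\mu^{k(t)}$, and denote the mean curvature of $\mu^\tau_t$ by $H^\tau(t,\cdot)$.

\begin{theorem}[Convergence to a Brakke flow]\label{thm:main}
Assume (S1--2) and let $E^0$ be as in Definition \ref{def:flow}. For every sequence $\tau\to0$ and every choice of discrete flows, there is a subsequence along which, for all $t\ge0$, the $E^\tau(t)$ converge in $L^1_{\mathrm{loc}}$ to a partition $E(t)$ and $\mu^\tau_t\rightharpoonup\mu_t$. The limit has the following properties.
\begin{itemize}
\item[(a)] $E(0)=E^0$, $\mu_0=\mu_{E^0}$, $\mu_{E(t)}\le\mu_t$, and $|\{E(t)\ne E(s)\}|\le C\Pe_0|t-s|^{1/2}$.
\item[(b)] $(\mu_t)_{t\ge0}$ is a Brakke flow. For a.e.\ $t$, the density of $\mu_t$ is at least $\sigma_{\min}$, and $\mu_t$ is integral if all $\sigma_{ij}$ are integers.
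\item[(c)] The phases are transported by the mean curvature $H$ of this flow. That is, for all $i$, all $0\le s<t$ and all $\varphi\in C^\infty_c([0,\infty)\times\R^d)$,
\[
\int_{E_i(t)}\!\varphi(t,\cdot)\d x-\int_{E_i(s)}\!\varphi(s,\cdot)\d x=\int_s^t\Big(\int_{E_i(r)}\!\partial_t\varphi\d x+\int_{\partial^*E_i(r)}\!\varphi\,H\cdot\nu_i\d\Ha^{d-1}\Big)\d r\,.
\]
\end{itemize}
\end{theorem}

The proof consists of four parts, which appear below under the same headings.
\begin{itemize}
\item[(i)] {\it Convergence at every time.} The rough inequality \eqref{eq:cut} bounds the variation in time of the surface measures.
\item[(ii)] {\it Identification of the motion field.} Allard's theorem shows that the weak limit of the discrete curvatures is the curvature of the limit.
\item[(iii)] {\it Lower semicontinuity of the dissipation.} We sum the discrete Brakke inequality and let first $\tau$ and then $\eps$ tend to zero.
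\item[(iv)] {\it The material derivative of the phases.} A blow-up shows that $(1,H)$ is tangent to the phase boundaries in space-time.
\end{itemize}
The arguments in (ii) and (iv) are adapted from Mugnai and R\"oger \cite{MR08} and from Stuvard and Tonegawa \cite{ST24}.

\begin{proof}
Subsequences are not relabelled. All measures are supported in $Q$ and have mass at most $\Pe_0$.\medskip

{\it (i) Convergence at every time.}
For $1\le a<b$ we sum \eqref{eq:vol} with $r=\sqrt{\tau/(b-a)}$ and use \eqref{eq:energy}. This gives
\begin{equation}\label{eq:holder}
\sum_{k=a+1}^b|\{E^k\ne E^{k-1}\}|\le C\Pe_0\sqrt{t_b-t_a}\,.
\end{equation}
By compactness in $BV$ and the Arzel\`a--Ascoli argument, a subsequence of $E^\tau(t)$ converges for all $t$, and the limit obeys the H\"older estimate in (a).

Let $\varphi\in C_c^\infty(\R^d)$ be nonnegative. By \eqref{eq:cut} with $G=F$ and \eqref{eq:holder}, the increasing variation of the bounded function $t\mapsto\int\varphi\d\mu^\tau_t$ is bounded on bounded intervals, uniformly in $\tau$. Hence so is its total variation. Helly's theorem, applied to a countable dense family of such $\varphi$, yields $\mu^\tau_t\rightharpoonup\mu_t$ for all $t$ along a subsequence. Lower semicontinuity gives $\mu_{E(t)}\le\mu_t$.

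Finally, $\W_1\le\tau\Pe_0$ and $d_{E^0}>0$ a.e., so that $|\{E^1\ne E^0\}|\to0$. Thus $E(0)=E^0$ and $\mu_{E^0}\le\mu_0$. Equality holds because $\mu_0(\R^d)\le\Pe_0$. This proves (a).\medskip

{\it (ii) Identification of the motion field.}
Let $b_\tau(t)=\int|H^\tau(t,\cdot)|^2\d\mu^\tau_t$. By \eqref{eq:EL} and \eqref{eq:energy},
\begin{equation}\label{eq:HL2}
\int_0^\infty b_\tau\d t\le C\Pe_0\,.
\end{equation}
The space-time measures $\mu^\tau=\mu^\tau_t\d t$ converge to $\mu=\mu_t\d t$. By \eqref{eq:HL2}, a subsequence satisfies $H^\tau\mu^\tau\rightharpoonup H\mu$ for some $H\in L^2(\mu)$, see \cite[Theorem 2.34 and Example 2.36]{AFP00}.

By Fatou's lemma, $\liminf_{\tau\to0}b_\tau(t)<\infty$ for a.e.\ $t$. For such $t$, (A) shows that $\mu_t$ is rectifiable and has the density properties stated in (b). It also shows that $\delta\mu^\tau_t(X)\to\delta\mu_t(X)$ along every subsequence on which $b_\tau(t)$ is bounded. Hence, for $X\in C^1_c(\R^d,\R^d)$ and $M>0$, the functions
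\[
t\mapsto\mathbf 1_{\{b_\tau(t)\le M\}}\,|\delta\mu^\tau_t(X)-\delta\mu_t(X)|
\]
are uniformly bounded and tend to $0$ a.e. The set $\{b_\tau>M\}$ has measure at most $C\Pe_0/M$. It follows that $\delta\mu^\tau_t(X)\to\delta\mu_t(X)$ in $L^1_{\mathrm{loc}}([0,\infty))$. Therefore $\delta\mu_t(X)=-\int H\cdot X\d\mu_t$ for a.e.\ $t$. Using a countable dense family of fields $X$, we see that $H(t,\cdot)$ is the mean curvature of $\mu_t$ for a.e.\ $t$.

To see that $H$ is normal, fix such a $t$ and a subsequence with $b_\tau(t)\le M$. Along it, $H^\tau(t,\cdot)\mu^\tau_t\rightharpoonup H(t,\cdot)\mu_t$. The fields $H^\tau$ are normal by \eqref{eq:EL}. Thus, for continuous fields $L$ of matrices and $X$ of vectors, (A) gives
\[
\Big|\int H\cdot LX\d\mu_t\Big|=\lim\Big|\int H^\tau\cdot(L-T_x\mu^\tau_t)X\d\mu^\tau_t\Big|\le M^{\frac12}\,\|(L-T_x\mu_t)X\|_{L^2(\mu_t)}\,.
\]
Letting $L\to T_x\mu_t$ in $L^2(\mu_t)$ shows that the tangential part of $H$ vanishes.\medskip

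{\it (iii) Lower semicontinuity of the dissipation.}
Fix $0\le s<t$, a nonnegative test function $\varphi$, and $\eps\in(0,\eps_0)$. For $k\ge2$ let $\psi^\tau$ equal, on the time interval $(t_{k-1},t_k]$, the function provided by Proposition \ref{prop:brakke} for the $k$-th step. On $[0,\tau]$ let $\psi^\tau=1$. By Proposition \ref{prop:most} with $R=4/\eps$, the integral of $1-\psi^\tau$ with respect to $\mu^\tau$ over any bounded time interval tends to $0$. Together with \eqref{eq:HL2} and the Cauchy--Schwarz inequality, this implies
\begin{equation}\label{eq:psiH}
\psi^\tau H^\tau\mu^\tau\rightharpoonup H\mu\,.
\end{equation}
We apply \eqref{eq:onestep} to $\varphi(t_k,\cdot)$ and sum over $k(s)<k\le k(t)$. With $I_\tau=(t_{k(s)},t_{k(t)})$ we obtain
\begin{align*}
\int\varphi(t,\cdot)\d\mu^\tau_t-\int\varphi(s,\cdot)\d\mu^\tau_s\le{}&\int_{I_\tau}\!\int\partial_t\varphi+\psi^\tau H^\tau\cdot\nabla\varphi-\varphi\,\psi^\tau|H^\tau|^2\d\mu^\tau_r\d r\\
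&+C_\varphi\,\eps(1+t)\Pe_0+o(1)
\end{align*}
as $\tau\to0$. Here, we used \eqref{eq:energy} for the first two error terms of \eqref{eq:onestep} and Proposition \ref{prop:most} for the third. Shifting the time argument of $\varphi$ and of its derivatives by $O(\tau)$ also produces only $o(1)$, due to \eqref{eq:HL2}.

The left-hand side and the term with $\partial_t\varphi$ converge by (i). The transport term converges by \eqref{eq:psiH}, since by \eqref{eq:HL2} a time interval of length $h$ contributes only $O(\sqrt h)$ to it. For the last term we use $\psi^\tau|H^\tau|^2\ge|\psi^\tau H^\tau|^2$, \eqref{eq:psiH} and the lower semicontinuity theorem \cite[Theorem 2.34]{AFP00} to get
\[
\liminf_{\tau\to0}\int_{I_\tau}\!\int\varphi\,\psi^\tau|H^\tau|^2\d\mu^\tau_r\d r\ge\int_s^t\!\!\int\varphi|H|^2\d\mu_r\d r\,.
\]
Thus \eqref{eq:brakke} holds up to the error $C_\varphi\eps(1+t)\Pe_0$. The limit flow does not depend on $\eps$, so we may let $\eps\to0$. This proves (b).\medskip

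{\it (iv) The material derivative of the phases.}
Let $\chi$ be the characteristic function of $\{(t,x):t>0,\ x\in E_i(t)\}$, and let $\chi^\tau$ be its discrete counterpart. By \eqref{eq:holder} and (a), $\chi$ has locally bounded variation in $(0,\infty)\times\R^d$, and $|\nabla\chi|\le\mu/\sigma_{\min}$.

We claim that also $|\partial_t\chi|\ll\mu$. Let $K\subset(0,\infty)\times\R^d$ be compact, $\ell>0$, and let $\gamma>0$ be small. We apply \eqref{eq:vol} with $r=\ell\tau$ to the time slices of $B_\gamma(K)$ and sum. For small $\tau$ this gives
\[
|\partial_t\chi^\tau|(B_\gamma(K))\le C\ell\,\mu^\tau(B_{2\gamma}(K))+C\Pe_0/\ell\,.
\]
Letting $\tau\to0$ and then $\gamma\to0$, we obtain $|\partial_t\chi|(K)\le C\ell\mu(K)+C\Pe_0/\ell$. Since $\ell$ is arbitrary, the claim follows.

Let $\mathcal M$ be the reduced boundary of $\{\chi=1\}$ in $(0,\infty)\times\R^d$ and $n$ its normal. We have shown that $\Ha^d\res\mathcal M\ll\mu$. Hence, in the Lebesgue decomposition $\mu=\beta\,\Ha^d\res\mathcal M+\mu^{\mathrm{sing}}$, the density $\beta$ is positive $\Ha^d$-a.e.\ on $\mathcal M$. By \eqref{eq:brakke}, the distribution
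\[
\lambda(\zeta)=\int(1,H)\cdot\nabla_{t,x}\zeta\d\mu
\]
is nonnegative, and thus a Radon measure. By the differentiation theorem for measures and De Giorgi's structure theorem, $\Ha^d$-a.e.\ $z\in\mathcal M$ has the following two properties. The ratio $\lambda(B_r(z))/r^d$ stays bounded as $r\to0$. The blow-ups at $z$ of the vector measure $(1,H)\mu$, normalized by $r^{-d}$, converge to $\beta(z)(1,H(z))\,\Ha^d\res n(z)^\perp$.

We test $\lambda$ with $r^{1-d}\zeta((\cdot-z)/r)$, where $\zeta\in C_c^\infty(\R^{1+d})$. The result is $O(r)$ by the first property. By the second, it converges to
\[
\beta(z)\,(1,H(z))\cdot\int_{n(z)^\perp}\nabla_{t,x}\zeta\d\Ha^d=\beta(z)\,\big((1,H(z))\cdot n(z)\big)\int_{n(z)^\perp}\partial_{n(z)}\zeta\d\Ha^d\,.
\]
Therefore $(1,H)\cdot n=0$ a.e.\ on $\mathcal M$, which means $\partial_t\chi+H\cdot\nabla\chi=0$ as measures. Since $\nabla\chi=-\nu_i\,\Ha^{d-1}\res\partial^*E_i(t)\d t$ and $t\mapsto E(t)$ is continuous in $L^1_{\mathrm{loc}}$, this is (c).
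\end{proof}

\begin{corollary}[Flat flows are Brakke flows]\label{cor:two}
Let $E^0\subset\R^d$, $d\ge2$, be a bounded set of finite perimeter with $|\partial E^0|=0$, and let $(E(t))_{t\ge0}$ be any flat flow of \eqref{eq:ATW} starting from $E^0$. Then there is an integral Brakke flow $(\mu_t)_{t\ge0}$ with $\mu_0=\Ha^{d-1}\res\partial^*E^0$ and $\mu_t\ge\Ha^{d-1}\res\partial^*E(t)$ for all $t$. It is a limit of the discrete surface measures, and $E(t)$ moves with its mean curvature in the sense of Theorem \ref{thm:main}(c).
\end{corollary}
\begin{proof}
We apply Theorem \ref{thm:main} with $N=2$ and $\sigma_{12}=1$ to the sequence that defines the flat flow. By \eqref{eq:holder}, the limit does not depend on how $t/\tau$ is rounded in the interpolation.
\end{proof}

\begin{remark}[The conditional theorem]
Suppose, as in \cite{LS95}, that $\int_0^{t_*}\Pe[E^\tau(t)]\d t\to\int_0^{t_*}\Pe[E(t)]\d t$. Then (a) implies $\mu_t=\mu_{E(t)}$ for a.e.\ $t<t_*$. Hence $H$ is the mean curvature of the phase boundaries themselves, and (c) becomes the distributional formulation of \cite{LS95}. Theorem \ref{thm:main} does not assert this convergence of energies. It shows that area hidden in the limit moves by mean curvature as well.
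\end{remark}

\section{Conclusions and outlook}
We have shown that the variational time discretization of mean curvature flow converges, along subsequences and without assumptions on the energies, to a Brakke flow that transports the phases. Each step is split into two parts. On most of the interface it is a transport along a matching deformation, and a Taylor expansion gives the sharp dissipation \eqref{eq:FG}. On the remainder, one partition is exchanged for the other at the cost \eqref{eq:cut}, which vanishes in the limit by Proposition \ref{prop:most}. The following questions are not answered here:
\begin{itemize}
\item[-] for which initial data the limit satisfies $\mu_t=\mu_{E(t)}$ for a.e.\ $t$,
\item[-] how to treat mobilities other than $1/\sigma_{ij}$, for which sheets of different type would have to be followed separately after they merge, and
\item[-] whether the result holds for anisotropic energies, for which a substitute for (A) is required.
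\end{itemize}

{\small
\begin{thebibliography}{ATW93}
\bibitem[All72]{Al72} W.~K. Allard. On the first variation of a varifold. \emph{Ann. of Math.}, 95:417--491, 1972.
\bibitem[ATW93]{ATW93} F.~Almgren, J.~E. Taylor, and L.~Wang. Curvature-driven flows: a variational approach. \emph{SIAM J. Control Optim.}, 31:387--438, 1993.
\bibitem[AFP00]{AFP00} L.~Ambrosio, N.~Fusco, and D.~Pallara. \emph{Functions of Bounded Variation and Free Discontinuity Problems}. Oxford University Press, 2000.
\bibitem[BK18]{BK18} G.~Bellettini and S.~Yu. Kholmatov. Minimizing movements for mean curvature flow of partitions. \emph{SIAM J. Math. Anal.}, 50:4117--4148, 2018.
\bibitem[BER15]{BER15} B.~Berkels, A.~Effland, and M.~Rumpf. Time discrete geodesic paths in the space of images. \emph{SIAM J. Imaging Sci.}, 8:1457--1488, 2015. arXiv:1503.02001.
\bibitem[Bra78]{Br78} K.~A. Brakke. \emph{The Motion of a Surface by its Mean Curvature}. Princeton University Press, 1978.
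\bibitem[Cha04]{Ch04} A.~Chambolle. An algorithm for mean curvature motion. \emph{Interfaces Free Bound.}, 6:195--218, 2004.
\bibitem[DL20]{DL20} G.~De~Philippis and T.~Laux. Implicit time discretization for the mean curvature flow of mean convex sets. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.}, 21:911--930, 2020.
\bibitem[GT01]{GT01} D.~Gilbarg and N.~S. Trudinger. \emph{Elliptic Partial Differential Equations of Second Order}. Springer, 2001.
\bibitem[HL21]{HL21} S.~Hensel and T.~Laux. A new varifold solution concept for mean curvature flow: convergence of the Allen--Cahn equation and weak-strong uniqueness. arXiv:2109.04233, 2021.
\bibitem[Ilm93]{Il93} T.~Ilmanen. Convergence of the Allen--Cahn equation to Brakke's motion by mean curvature. \emph{J. Differential Geom.}, 38:417--461, 1993.
\bibitem[Ilm94]{Il94} T.~Ilmanen. Elliptic regularization and partial regularity for motion by mean curvature. \emph{Mem. Amer. Math. Soc.}, 108(520), 1994.
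\bibitem[JN24]{JN24} V.~Julin and J.~Niinikoski. Consistency of the flat flow solution to the volume preserving mean curvature flow. \emph{Arch. Ration. Mech. Anal.}, 248, 2024.
\bibitem[KT17]{KT17} L.~Kim and Y.~Tonegawa. On the mean curvature flow of grain boundaries. \emph{Ann. Inst. Fourier}, 67:43--142, 2017.
\bibitem[LO16]{LO16} T.~Laux and F.~Otto. Convergence of the thresholding scheme for multi-phase mean-curvature flow. \emph{Calc. Var. Partial Differential Equations}, 55:129, 2016.
\bibitem[LO20]{LO20} T.~Laux and F.~Otto. Brakke's inequality for the thresholding scheme. \emph{Calc. Var. Partial Differential Equations}, 59:39, 2020.
\bibitem[LS18]{LSi18} T.~Laux and T.~M. Simon. Convergence of the Allen--Cahn equation to multiphase mean curvature flow. \emph{Comm. Pure Appl. Math.}, 71:1597--1647, 2018.
\bibitem[Leo01]{Le01} G.~P. Leonardi. Infiltrations in immiscible fluids systems. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 131:425--436, 2001.
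\bibitem[LS95]{LS95} S.~Luckhaus and T.~Sturzenhecker. Implicit time discretization for the mean curvature flow equation. \emph{Calc. Var. Partial Differential Equations}, 3:253--271, 1995.
\bibitem[Mag12]{Ma12} F.~Maggi. \emph{Sets of Finite Perimeter and Geometric Variational Problems}. Cambridge University Press, 2012.
\bibitem[MR08]{MR08} L.~Mugnai and M.~R\"oger. The Allen--Cahn action functional in higher dimensions. \emph{Interfaces Free Bound.}, 10:45--78, 2008.
\bibitem[SW20]{SW20} F.~Schulze and B.~White. A local regularity theorem for mean curvature flow with triple edges. \emph{J. Reine Angew. Math.}, 758:281--305, 2020.
\bibitem[Sim83]{Si83} L.~Simon. \emph{Lectures on Geometric Measure Theory}. Australian National University, 1983.
\bibitem[ST24]{ST24} S.~Stuvard and Y.~Tonegawa. On the existence of canonical multi-phase Brakke flows. \emph{Adv. Calc. Var.}, 17:33--78, 2024.
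\bibitem[Tam82]{Tam82} I.~Tamanini. Boundaries of Caccioppoli sets with H\"older-continuous normal vector. \emph{J. Reine Angew. Math.}, 334:27--39, 1982.
\bibitem[Tas24]{Ta24} K.~Tashiro. Existence of BV flow via elliptic regularization. \emph{Hiroshima Math. J.}, 54, 2024.
\bibitem[Ton03]{To03} Y.~Tonegawa. Integrality of varifolds in the singular limit of reaction-diffusion equations. \emph{Hiroshima Math. J.}, 33:323--341, 2003.
\bibitem[Whi96]{Wh96} B.~White. Existence of least-energy configurations of immiscible fluids. \emph{J. Geom. Anal.}, 6:151--161, 1996.
\end{thebibliography}
}

\end{document}
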